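\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Herm}{\mathcal{H}}
\newcommand{\Brj}{\mathcal{B}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\area}{\operatorname{area}}

\title[Indifferent cycles of exponential maps]{Disconnected escaping sets and Siegel disks of exponential maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the escaping set of $f_a(z)=e^z+a$ is disconnected whenever $f_a$ has a non-repelling cycle, whatever its rotation number. This includes all Cremer parameters, where the escaping set is dense in the plane. We also show that a Siegel disk of $f_a$ is unbounded if and only if its rotation number satisfies Herman's condition, and that $a$ is then accessible from a disk of the cycle. This determines which exponential maps have connected Julia sets.
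\end{abstract}

\maketitle

\section{Introduction}

Let $f=f_a$ be the \emph{exponential map} $z\mapsto e^z+a$. Its only singular value is the omitted value $a$. The \emph{escaping set} of $f$ is
\[ I(f):=\{z\in\C: f^n(z)\to\infty\}, \]
and its closure is the Julia set $J(f)$ \cite{EL}. See \cite{BR} for a survey.

If $f$ has an attracting or parabolic cycle, then both sets are disconnected. In contrast, $I(f)$ is connected when $a=0$ \cite{R10} and when $a$ is preperiodic \cite{Ja}. Rempe \cite{R11} proved that $I(f)$ is connected when $a$ escapes, and also when $a\in J(f)\setminus I(f)$ is accessible from $I(f)$ and has non-periodic kneading sequence.

Rempe suggested that $I(f)$ might be connected whenever all cycles are repelling. He also noted that a Siegel disk of bounded type should disconnect $J(f)$, subject to the conjecture that $a$ is accessible from the disk (see also \cite{R07}). No prediction was made for other irrationally indifferent cycles. In the Cremer case we have $J(f)=\C$, so there is no Fatou component with which to separate escaping points. We treat all of these cases.

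\begin{thm}\label{thm:main}
If an exponential map $f$ has a non-repelling cycle, then $I(f)$ is disconnected. In fact, for every $z\in I(f)$ the points $z+2\pi ik$, $k\in\Z$, belong to different components of $I(f)$.
\end{thm}

\begin{remark}[1]
For $a=2\pi i\theta-e^{2\pi i\theta}$, the point $2\pi i\theta$ is fixed with multiplier $e^{2\pi i\theta}$, and it is a Cremer point for generic $\theta\in\R$. So there are exponential maps whose escaping set is dense in $\C$ and disconnected.
\end{remark}

\begin{remark}[2]
The theorem shows that Rempe's condition, that all cycles be repelling, is necessary for connectedness. We do not address its sufficiency.
\end{remark}

The separating sets are built from the following continuum.

\begin{thm}\label{thm:continuum}
Let $f=f_a$ have a cycle of period $p$ with multiplier $e^{2\pi i\theta}$, where $\theta$ is irrational, and let $q_n$ be the denominators of the convergents of $\theta$. Then there is a continuum $K\subset\C$, containing $a$ and a point of the cycle, such that $\bigcup_n f^{pq_n}(K)$ is bounded. In particular, $K\cap I(f)=\emptyset$. Moreover, $f^{pq_n}(a)\to a$.
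\end{thm}

The same estimates describe Siegel disks. Let $\Herm$ be the set of \emph{Herman numbers}: the irrational $\theta$ for which every analytic circle diffeomorphism with rotation number $\theta$ is analytically linearizable. This set contains all Diophantine numbers, and was characterized arithmetically by Yoccoz \cite{Yo}.

\begin{thm}\label{thm:siegel}
Let $f=f_a$ have a cycle of Siegel disks with rotation number $\theta$.
\begin{enumerate}
\item[(a)] If $\theta\in\Herm$, then one of the disks contains a curve that lands at $a$, and each of them contains a curve to $\infty$.
\item[(b)] If $\theta\notin\Herm$, then every Fatou component of $f$ is bounded, and none has $a$ on its boundary.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:julia}
The Julia set of an exponential map is a disconnected subset of $\C$ if and only if the map has an attracting cycle, a parabolic cycle, or a cycle of Siegel disks with rotation number in $\Herm$.
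\end{cor}

Herman \cite{He} showed that invariant Siegel disks of exponential maps with Diophantine rotation number are unbounded, and by \cite{Yo} his argument applies to all of $\Herm$. Rempe \cite{R04} showed that a cycle of unbounded Siegel disks has $a$ on its boundary. The main new assertions of Theorem~\ref{thm:siegel} are accessibility for the whole class $\Herm$, and the converse (b).

For polynomials much more is known. Cheraghi \cite{Ch} and Shishikura and Yang \cite{SY} showed that a quadratic Siegel disk of high type has the critical point on its boundary exactly when $\theta\in\Herm$; an extension to all rotation numbers is announced in \cite{Li}. Dudko and Lyubich \cite{DL} proved a priori bounds for all neutral quadratic polynomials. They deduced the existence of a ``mother hedgehog'', which joins the fixed point to the critical point and extends the local hedgehogs of P\'erez-Marco \cite{PM}. Multicritical bounds are obtained in \cite{DLZ}. These works concern critical points of finite order, whereas exponential maps have a logarithmic singularity. We use none of their results.

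Our bounds come from parameter space. We first show that a map with $n$ postsingular points has no multiplier within $c/n^2$ of the unit circle. Hence the first $N$ points of the singular orbit move holomorphically on a parameter disk of radius about $1/N^2$. This disk contains attracting parameters, where the orbit is the image of a lattice under a univalent map. For $N$ comparable to $q_n$ the lattice has bounded geometry, and this property is carried back to $f$. We then compare the universal covers of the resulting punctured planes for different $n$.

Several ingredients have precedents. Comparing the hyperbolic metrics of a punctured sphere and its preimage goes back to Thurston \cite{DH}; for area arguments of this type compare recent work on wandering domains \cite{DPU}. Holomorphic motions of finite sets near an indifferent parameter were used by Buff and Ch\'eritat \cite{BC}. The way in which Herman's condition arises from a recursion for heights follows Yoccoz \cite{Yo} and Cheraghi \cite{Ch}.

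\subsection*{Structure of the article.} Section~\ref{sec:background} collects background and proves the multiplier bound. Section~\ref{sec:bounds} establishes the a priori bounds at a single scale, and Section~\ref{sec:scales} compares different scales. Theorems~\ref{thm:main} and~\ref{thm:continuum} are proved in Section~\ref{sec:proof}, and Theorem~\ref{thm:siegel} and its corollary in Section~\ref{sec:siegel}.

\subsection*{Basic notation.} We write $\HH$ for the upper half-plane; hyperbolic metrics have curvature $-1$. The letters $c$ and $C$ denote positive constants that may change from line to line. From Section~\ref{sec:bounds} on, they depend only on $f$ unless stated otherwise. We write $u\asymp v$ if $cv\le u\le Cv$.

\section{Punctured planes and multipliers}\label{sec:background}

We use the following standard facts about an exponential map $f=f_a$; see \cite{EL} and \cite[Section 2]{RS}. It has at most one non-repelling cycle. Every Fatou component is eventually mapped to an attracting basin, a parabolic basin or a Siegel disk. The immediate basin of an attracting or parabolic cycle contains $a$, while $a\in J(f)$ if there is a Siegel disk. The multiplier of an irrationally indifferent cycle is a non-constant holomorphic function of the parameter near $a$.

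\subsection*{Horoballs}
Let $P\subset\C$ be finite with $\#P\geq2$, and let $\chi:\HH\to\C\setminus P$ be a universal covering. Given a cusp $x\in\partial\HH$, change coordinates so that $x=\infty$ and its stabilizer is generated by $\zeta\mapsto\zeta+1$. We call $\{\im\zeta>1/A\}$ the \emph{horoball of size $A$} at $x$. For finite $x$, its Euclidean diameter is proportional to $A$. We need four facts.
\begin{enumerate}
\item[(H1)] Horoballs of size $1$ are pairwise disjoint and project to punctured disks. A lift of a simple complete geodesic that does not end at $x$ avoids the horoball of size $2$ at $x$.
\item[(H2)] Let $\Phi:\HH\to\HH$ be a holomorphic map between two such covers, with $\Phi\circ T'=T\circ\Phi$, where $T'$ and $T$ generate the stabilizers of cusps $x'$ and $x$. Then $\Phi$ maps the horoball of size $A$ at $x'$ into the horoball of size $A$ at $x$.
\item[(H3)] If $x$ lies over $u\in P$, then the horoball of size $A$ at $x$ projects into the disk of radius $C(A)\dist(u,P\setminus\{u\})$ around $u$.
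\item[(H4)] Let $\Phi:\HH\to\HH$ be holomorphic with $\Phi(\zeta+1)=\Phi(\zeta)+1$. Then $\Phi(\zeta)-\zeta$ has a finite limit as $\im\zeta\to\infty$, and $V(\zeta):=\im\Phi(\zeta)-\im\zeta$ satisfies
\[ V(\zeta)\geq0\qquad\text{and}\qquad |\Phi'(\zeta)-1|\le V(\zeta)/\im\zeta. \]
\end{enumerate}
For (H1) see \cite[Chapter 4]{Bu}; its second part holds because a semicircle of radius greater than $1/2$ crosses its translate by $1$. Facts (H2) and (H4) follow from the Schwarz lemma. For (H3), apply (H2) to the inclusion of $\C\setminus P$ in $\C\setminus\{u,u'\}$, where $u'\in P$ is closest to $u$, and rescale. By (H4), the maximum principle applies to $\Phi(\zeta)-\zeta$ on every half-plane $\{\im\zeta\geq h\}$ with $h>0$.

\subsection*{Postsingularly finite maps}

\begin{prop}\label{prop:multiplier}
There is an absolute constant $c_0>0$ with the following property. Let $F$ be a transcendental entire function. Let $P$ be a set of $n\geq2$ points that contains the singular values of $F$ and satisfies $F(P)\subset P$. If $z_0\in P$ is a fixed point with multiplier $\mu\neq0$, then $\log|\mu|\geq c_0/n^2$.
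\end{prop}

\begin{proof}
Set $X:=\C\setminus P$ and $X':=\C\setminus F^{-1}(P)\subsetneq X$, so that $F:X'\to X$ is a covering. Choose a universal covering $\chi:\HH\to X$ for which $\infty$ lies over $z_0$ and has stabilizer generated by $\zeta\mapsto\zeta+1$. Using the branch of $F^{-1}$ that fixes $z_0$, we get a universal covering $\chi'=F^{-1}\circ\chi$ of $X'$, and a map $\Phi$ as in (H4) with $\chi\circ\Phi=\chi'$. Since $\Phi$ is not onto, $V>0$. The limit of $V$ at $\infty$ is $\epsilon:=\log|\mu|/2\pi$. So $V$ has mean $\epsilon$ on every horizontal line, and $V(\zeta)\le\epsilon\coth(\pi\im\zeta)$ by Harnack's inequality.

Let $y$ be minimal such that $\chi$ is injective modulo $\Z$ on $\{\im\zeta>y\}$. Then $y\le1$ by (H1), and $1/y\le\area(X)<2\pi n$. It therefore suffices to show that $\epsilon\geq cy^2$. By minimality, there are $\zeta_1,\zeta_2$ of height $y$, distinct modulo $\Z$, and a deck transformation $T$ of $\chi$ with $T\zeta_1=\zeta_2$.

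Suppose first that $\chi'(\zeta_1)=\chi'(\zeta_2)$. The points $\Phi(\zeta_1)$ and $\Phi(\zeta_2)$ lie above height $y$ and have the same image under $\chi$, so they differ by an integer. Thus $\Phi$ is not injective on the line $\{\im\zeta=y\}$, and $|\Phi'-1|\geq1$ somewhere on this line. By (H4), $\epsilon\geq y\tanh(\pi y)\geq cy^2$.

Otherwise $\chi'\circ T$ and $\chi'$ are different lifts of $\chi$ under $F$, so they differ at every point. Let $\Omega$ and $\Omega'$ be the images of $\{\im\zeta>y/2\}$ under $\chi$ and $\chi'$. Then $\Omega'\subset\Omega=F(\Omega')$. Let $D$ be the open disk of hyperbolic diameter $\log2$ whose lowest boundary point is $\zeta_1$. Then $\chi$ is injective on $D$, and both $D$ and $T(D)$ lie above height $y/2$. So every point of $\chi(D)$ has at least two preimages in $\Omega'$ under $F$. Hence
\[ \area_{X'}(\Omega')\geq\area_X(\Omega)+\area_{\HH}(D)\geq\area_X(\Omega')+c. \]
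On the other hand, at height $u$ the hyperbolic derivative of $\Phi$ satisfies $1\geq\|D\Phi\|\geq1-2V/u$ by (H4). So $1-\|D\Phi\|^2\le4V/u$, and
\[ \area_{X'}(\Omega')-\area_X(\Omega')\le\int_{y/2}^\infty\frac{4\epsilon}{u^3}\,du=\frac{8\epsilon}{y^2}. \]
Again $\epsilon\geq cy^2$.
\end{proof}

\section{Finite pieces of the singular orbit}\label{sec:bounds}

In this section and the next, fix $f=f_a$ with a cycle of period $p$ and multiplier $e^{2\pi i\theta}$, where $\theta\in(0,1)$ is irrational. Set $F:=f^p$ and $v_j:=F^j(a)$. Let $P_N$ consist of the cycle and the points $f^i(a)$ with $0\le i<p(N+1)$, and set $X_N:=\C\setminus P_N$.

Put $\alpha_0:=\theta$, let $\alpha_{l+1}$ be the fractional part of $1/\alpha_l$, and put $\beta_l:=\alpha_0\cdots\alpha_l$ and $\beta_{-1}:=1$. Let $\tau_l$ be the element of $q_l\theta+\Z$ closest to $0$. Recall that, for $l\geq1$,
\[ \frac1{2q_{l+1}}<|\tau_l|=\beta_l<\frac1{q_{l+1}},\qquad q_{l+2}\geq2q_l,\qquad\alpha_l\alpha_{l+1}<\frac12. \]
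For $t=j\theta+k$ with $j,k\in\Z$, write $j(t):=j$, and define
\[ \Lambda_N:=\{t\in\theta\Z+\Z:0\le j(t)\le N\}. \]
If $q=q_l$ and $j(t)$ ranges over $q$ consecutive integers, then the gaps between the numbers $t$ have lengths between $1/(2q)$ and $2/q$. We assume throughout that $l\geq l_0$, where $l_0$ is sufficiently large.

\subsection*{Attracting perturbations}
There are $k\geq1$ and a local parameter $\omega$ centred at $a$ in which the cycle has multiplier $\exp(2\pi i(\theta+i\omega^k))$. For small $s\geq0$, let $f_s$ be the map given by $\omega=s^{1/k}\geq0$. Let $a(s)$ be its singular value and $F_s:=f_s^p$.

If two of the points listed in the definition of $P_N$ coincide for some parameter, then $P_N$ is forward invariant for that parameter. So Proposition~\ref{prop:multiplier} gives $c_1>0$ such that, with $s_N:=c_1/N^2$ and $N$ large, these points move holomorphically and without collisions on the disk $\{|\omega^k|<2s_N\}$. By S\l odkowski's theorem \cite{Sl}, the motion extends to a holomorphic motion of $\C$. Consequently:
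\begin{equation}\label{eqn:qc}
\parbox{0.85\textwidth}{\emph{there is an isotopy $(h_s)_{0\le s\le s_N}$ of $\C$, with $h_0=\mathrm{id}$, that follows the points of $P_N$ and whose maps are quasiconformal with dilatation bounded independently of $N$.}}
\end{equation}

For $s>0$ the cycle attracts. Let $z_0(s)$ be the point of the cycle whose immediate basin under $F_s$ contains $a(s)$. This choice is continuous in $s$, and we set $z_0:=\lim_{s\to0}z_0(s)$. No other singular value of $F_s$ lies in this immediate basin.

Let $\psi_s$ be the inverse of the Koenigs coordinate at $z_0(s)$, so $F_s(\psi_s(w))=\psi_s(\mu w)$ with $\mu=e^{2\pi i(\theta+is)}$. This equation continues $\psi_s$ to larger and larger disks until the image contains $a(s)$. That must happen, by Liouville's theorem, and we normalize so that $\psi_s(1)=a(s)$. The same equation then continues $\psi_s$ to the star-shaped domain $\C\setminus\bigcup_{i\geq1}\mu^{-i}[1,\infty)$. The continuation is univalent, since the Koenigs coordinate is a left inverse.

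Set $\varphi_s(\xi):=\psi_s(e^{2\pi i\xi})$, and consider the lattice of points
\[ \xi_s(t):=t+is\,j(t),\qquad t\in\theta\Z+\Z. \]
Then $\varphi_s$ is defined outside the vertical slits that descend from the points $\xi_s(t)$ with $j(t)<0$. It is injective modulo $\Z$, and it maps $\xi_s(t)$ to $F_s^{j(t)}(a(s))$ when $j(t)\geq0$. The image of the vertical half-line rising from $\xi_s(j\theta)$ is an arc from $z_0(s)$ to $F^j_s(a(s))$, which we call the $j$-th \emph{leg}.

The legs are disjoint apart from $z_0(s)$, depend continuously on $s>0$, and are arranged around $z_0(s)$ in the cyclic order of the numbers $j\theta$. Transporting them back to $s=0$ by an isotopy that follows $P_N$, we obtain legs $0,\dots,N$ in $X_N$, well defined up to isotopy.

For $s>0$, the map $F_s^j$ takes leg $i$ onto leg $i+j$. This relation persists at $s=0$, in the following sense. Let $i\le N$ and $j\le M-N$. Then the lift under $F^j$, starting at $z_0$, of leg $i+j$ of $X_M$ is isotopic to leg $i$ of $X_N$. Indeed, an isotopy $h_s$ that follows $P_M$ lifts to the isotopy $z\mapsto\log\bigl(h_s(f(z))-a(s)\bigr)$ starting at the identity. After $pj$ such lifts we obtain an isotopy that, by continuity, still follows $P_N$.

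\subsection*{Universal covers}
Let $\chi_N:\HH\to X_N$ be a universal covering for which $\infty$ lies over $z_0$ and has stabilizer generated by $\zeta\mapsto\zeta+1$. The geodesic representatives of the legs are simple and disjoint, and their lifts starting at $\infty$ are vertical lines. So the real endpoints of these lines can be labelled $x_N(t)$, $t\in\Lambda_N$, in such a way that $x_N$ is increasing, $x_N(t+1)=x_N(t)+1$, and $x_N(t)$ lies over $v_{j(t)}$. We normalize so that $x_N(0)=0$. Let $B_N(t,A)$ be the horoball of size $A$ at $x_N(t)$, and write $A\,d_N(t)$ for its Euclidean diameter.

Let $M\geq N$, $\tau\in\Lambda_{M-N}$ and $j=j(\tau)$. Then $F^j:\C\setminus F^{-j}(P_M)\to X_M$ is a covering whose domain lies in $X_N$. So the branch of $F^{-j}$ that fixes $z_0$ gives a holomorphic map $\Phi^\tau_{M,N}:\HH\to\HH$, commuting with $\zeta\mapsto\zeta+1$, such that
\[ F^j\circ\chi_N\circ\Phi^\tau_{M,N}=\chi_M. \]
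It is determined up to adding an integer. It takes the vertical lifts of the legs $j,\dots,j+N$ to disjoint curves, in the same order, that end at the cusps $x_N(t)$. We fix the integer by requiring that $x_M(t+\tau)$ is sent to $x_N(t)$ for all $t\in\Lambda_N$. Then
\begin{equation}\label{eqn:compose}
\Phi^{\tau'}_{N,L}\circ\Phi^\tau_{M,N}=\Phi^{\tau+\tau'}_{M,L}\qquad\text{and}\qquad\Phi^{\tau+1}_{M,N}=\Phi^\tau_{M,N}-1.
\end{equation}
Since $F^j$ is locally injective, (H2) and (H4) give, for $t\in\Lambda_N$,
\begin{equation}\label{eqn:horo}
\Phi^\tau_{M,N}\bigl(B_M(t+\tau,A)\bigr)\subset B_N(t,A)\qquad\text{and}\qquad d_M(t+\tau)\le d_N(t).
\end{equation}

\begin{prop}[A priori bounds]\label{prop:bounds}
Let $q=q_l$ and $3q\le N\le5q$. If $t<t'$ are consecutive in $\Lambda_N$, then
\[ d_N(t)\asymp x_N(t')-x_N(t)\asymp1/q. \]
Moreover, $\chi_N$ is injective modulo $\Z$ on $\{\im\zeta>C/q\}$.
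\end{prop}

\begin{proof}
We first allow $q\le N\le11q$, and set $s:=s_N\asymp1/q^2$. The lattice $\{\xi_s(t)\}$ has covolume $s$. Its non-zero vectors have length at least $c/q$: use the real part if $|j(t)|<q$, and the imaginary part otherwise.

Let $t<t'$ be consecutive in $\Lambda_N$. The segment $e$ from $\xi_s(t)$ to $\xi_s(t')$ has length at most $C/q$ and has no lattice point in its interior. So all other lattice points have distance at least $c/q$ from $e$. Let $W$ be the neighbourhood of $e$ whose radius is a third of this bound. It avoids the slits, because $e$ lies in the closed upper half-plane and the tips of the slits lie below it. Thus $\varphi_s$ is univalent on $W$.

By \eqref{eqn:qc}, the set $h_s^{-1}(\varphi_s(W))$ is a topological disk that meets $P_N$ only in $v_{j(t)}$ and $v_{j(t')}$. It contains the \emph{edge} $h_s^{-1}(\varphi_s(e))$, whose complement in the disk has modulus at least $c$. So this disk, with its two punctures, is conformally equivalent to $\{|z|<r\}\setminus\{\pm1\}$ with $r\geq1+c$. In the latter surface, the horoballs of size $1$ at the two ends of the edge have bounded distance from each other along the edge. By (H2) and the Schwarz lemma, the same holds in $X_N$.

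Each edge and the two adjacent legs bound a triangle without punctures, and these triangles have disjoint interiors. Passing to geodesic representatives, we get ideal triangles in $X_N$ with disjoint interiors. They lift to the triangles with vertices $\infty$, $x_N(t)$ and $x_N(t')$. Write $g:=x_N(t')-x_N(t)$. The distance between $B_N(t,1)$ and $B_N(t',1)$ is $\log\bigl(g^2/(d_N(t)d_N(t'))\bigr)$, and we have just seen that it is bounded. On the other hand, legs are simple, so (H1) gives
\begin{equation}\label{eqn:gap}
g\geq\max\bigl(d_N(t),d_N(t')\bigr).
\end{equation}
Therefore
\begin{equation}\label{eqn:adjacent}
d_N(t)\asymp d_N(t')\asymp x_N(t')-x_N(t).
\end{equation}
An interval of length $2/q$ contains boundedly many points of $\Lambda_N$. Hence, given any $q$ consecutive integers in $[0,N]$, each $d_N(t)$ is comparable to some $d_N(t^*)$ with $j(t^*)$ among these integers.

Now let $3q\le N\le5q$. If $q\le j(t^*)<2q$, then \eqref{eqn:horo} and \eqref{eqn:gap} give
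\[ q\,d_N(t^*)\le\sum_{i=0}^{q-1}d_{2q}(t^*-i\theta)\le1. \]
Hence $d_N(t)\le C/q$ for all $t$.

For the lower bound, set $M:=2N+q\le11q$. Some gap between the points $x_M(t)$ is at least $1/(M+1)$. By \eqref{eqn:adjacent}, there is thus $t^*$ with $N\le j(t^*)<N+q$ and $d_M(t^*)\geq c/q$. For every $t\in\Lambda_N$ we have $t^*-t\in\Lambda_{M-N}$, so $d_N(t)\geq d_M(t^*)$ by \eqref{eqn:horo}.

Finally, the lifted triangles cover $\{\im\zeta>C/q\}$. This proves the last claim.
\end{proof}

Counting the points of $\Lambda_N$ in an interval, we obtain, for $3q\le N\le5q$ and all $t,t'\in\Lambda_N$,
\begin{equation}\label{eqn:lip}
c|t-t'|\le|x_N(t)-x_N(t')|\le C\bigl(|t-t'|+1/q\bigr).
\end{equation}

\begin{lem}\label{lem:onescale}
There is $\kappa\in(0,1/4)$ with the following property. Let $q=q_l$, let $(M,N)$ be $(4q,3q)$ or $(5q,4q)$, and write $\Phi^\tau:=\Phi^\tau_{M,N}$. Let $\tau,\tau'\in\Lambda_q$ and $\im\zeta\geq\kappa/q$. Then:
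\begin{enumerate}
\item[(a)] $\im\Phi^\tau(\zeta)\le\im\zeta+C/q$ and $|(\Phi^\tau)'(\zeta)-1|\le C/(q\im\zeta)$;
\item[(b)] $c|\tau-\tau'|-C/q\le|\Phi^\tau(\zeta)-\Phi^{\tau'}(\zeta)|\le C(|\tau-\tau'|+1/q)$;
\item[(c)] if $\tau\neq\tau'$, then every segment of length $C/q$ on the horizontal line at height $2\kappa/q$ contains a point where $|\Phi^\tau-\Phi^{\tau'}|\geq c/q$.
\end{enumerate}
\end{lem}

\begin{proof}
Consider the points $\omega_t:=x_M(t)+2i\kappa/q$ with $q\le j(t)<2q$. By \eqref{eqn:lip}, their gaps are at most $C/q$. Choose $\kappa$ so small that $\omega_t\in B_M(t,1/2)$. Then $\Phi^\tau(\omega_t)\in B_N(t-\tau,1/2)$ by \eqref{eqn:horo}. Different horoballs $B_N(\cdot,1/2)$ have Euclidean distance at least $c/q$, by \eqref{eqn:gap} and Proposition~\ref{prop:bounds}. This proves (c).

Every $\zeta$ of height $\kappa/q$ has bounded hyperbolic distance from some $\omega_t$. By the Schwarz lemma, $\Phi^\tau(\zeta)=x_N(t-\tau)+O(1/q)$ for all $\tau\in\Lambda_q$. Now (a) follows from the maximum principle and (H4). For (b), use \eqref{eqn:lip} and apply the maximum principle to $\Phi^\tau-\Phi^{\tau'}$ and to its real part.
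\end{proof}

\section{Comparison between scales}\label{sec:scales}

Write $\chi^l$, $x^l$ and $B^l$ for $\chi_N$, $x_N$ and $B_N$ with $N=4q_l$. Set
\[ \iota_l:=\Phi^0_{4q_{l+1},4q_l}\qquad\text{and}\qquad\iota_{n,m}:=\iota_m\circ\dots\circ\iota_{n-1}, \]
so that $\chi^n=\chi^m\circ\iota_{n,m}$. We need estimates for $\iota_l$ that remain valid when $q_{l+1}/q_l$ is arbitrarily large.

In the next two propositions, we write $q=q_l$, $q'=q_{l+1}$, $\iota=\iota_l$, $y=\im\zeta$ and $V(\zeta)=\im\iota(\zeta)-y$. We also set
\[ \Phi^\tau:=\Phi^\tau_{4q,3q},\qquad\tilde\Phi^\tau:=\Phi^\tau_{4q',3q'},\qquad\Psi:=\Phi^0_{3q',3q}. \]
By \eqref{eqn:compose},
\begin{equation}\label{eqn:commute}
\Psi\circ\tilde\Phi^\tau=\Phi^\tau\circ\iota\qquad(\tau\in\Lambda_q).
\end{equation}
Fix a constant $C_1\geq1$, independent of $l$, with two properties. First, $\Psi$ is injective above height $C_1/(2q')$. This is possible by Proposition~\ref{prop:bounds}, since $\chi_{3q}\circ\Psi=\chi_{3q'}$. Second, the derivatives of $\Phi^0$ and $\tilde\Phi^0$ are within $1/2$ of $1$ at heights at least $C_1/q$ and $C_1/q'$, respectively. This is possible by Lemma~\ref{lem:onescale}(a).

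\begin{prop}\label{prop:upper}
Suppose that $y\geq C_1/q'$.
\begin{enumerate}
\item[(a)] We have $|\iota'(\zeta)-1|\le C/(qy)$.
\item[(b)] If $t\in\Lambda_{4q}$, $A\geq1$ and $|\re\zeta-x^{l+1}(t)|\le Ay$, then
\[ \bigl|(\iota(\zeta)-x^l(t))-(\zeta-x^{l+1}(t))\bigr|\le\frac Cq\bigl(1+\log A+\log(q'y)\bigr). \]
\item[(c)] If $y\geq C_1/q$, then $qV(\zeta)\le C(1+\log(q'/q))$.
\end{enumerate}
\end{prop}

\begin{proof}
For $t\in\Lambda_{4q}$, the point $\zeta_t:=x^{l+1}(t)+iC_1/q'$ lies in $B^{l+1}(t,C)$. So \eqref{eqn:horo} gives
\begin{equation}\label{eqn:tip}
|\iota(\zeta_t)-x^l(t)|\le C/q.
\end{equation}
In the setting of (b), the point $\zeta$ can be joined to $\zeta_t$ without going below height $C_1/q'$, by a path of hyperbolic length at most $\log(q'y)+2\log(1+A)$. Hence (b) follows from (a).

Let $\tau:=\tau_{l-1}$, so that $1/(2q)<|\tau|<1/q$. By Lemma~\ref{lem:onescale}(b), there is a constant $C_2$ such that, if $q'>C_2q$, then
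\begin{equation}\label{eqn:displace}
|\tilde\Phi^\tau(\zeta)-\tilde\Phi^0(\zeta)|\geq c/q\qquad(y\geq C_1/q').
\end{equation}
If $q'\le C_2q$, then the points $\zeta_t$ have gaps at most $C/q'$. In this case \eqref{eqn:tip}, Harnack's inequality and the maximum principle give $V\le C/q$ for $y\geq C_1/q'$, and (a) and (c) follow. So we may assume \eqref{eqn:displace}.

We first show that
\begin{equation}\label{eqn:deriv}
|\iota'(\zeta)|\le C\max\bigl(1,1/(qy)\bigr).
\end{equation}
If $\im\iota(\zeta)<C_1/q$, this follows from the Schwarz lemma. Otherwise, set $\zeta_1:=\tilde\Phi^0(\zeta)$ and $\zeta_2:=\tilde\Phi^\tau(\zeta)$. Both have height at least $y$, and $|\zeta_1-\zeta_2|\geq c/q$. By \eqref{eqn:commute} and Lemma~\ref{lem:onescale}(b), we have $|\Psi(\zeta_1)-\Psi(\zeta_2)|\le C/q$. Apply Koebe's one-quarter theorem to $\Psi$ on the disk of radius $\min(y/2,c/q)$ around $\zeta_1$. This gives
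\begin{equation}\label{eqn:derivPsi}
|\Psi'(\zeta_1)|\le C\max\bigl(1,1/(qy)\bigr).
\end{equation}
Differentiating $\Psi\circ\tilde\Phi^0=\Phi^0\circ\iota$ yields \eqref{eqn:deriv}. This proves (a) for $y\le2C_1/q$.

Now let $\zeta$ and $\zeta^*$ be any two points of height $C_1/q$, and set $\zeta_1:=\tilde\Phi^0(\zeta)$. The points $\tilde\Phi^{\tau'}(\zeta^*)$, $\tau'\in\Lambda_q$, have heights between $C_1/q$ and $C/q$. They form a set invariant under $\Z$, and consecutive ones have distance at most $C/q$ by Lemma~\ref{lem:onescale}(b). So one of them, say $\zeta_2=\tilde\Phi^{\tau'}(\zeta^*)$, is within $C/q$ of $\zeta_1$. By \eqref{eqn:derivPsi} and Koebe's distortion theorem,
\[ |\Phi^0(\iota(\zeta))-\Phi^{\tau'}(\iota(\zeta^*))|=|\Psi(\zeta_1)-\Psi(\zeta_2)|\le C/q. \]
By Lemma~\ref{lem:onescale}(a), it follows that $|V(\zeta)-V(\zeta^*)|\le C/q$.

So the oscillation of $V$ is at most $C/q$ on the line at height $C_1/q$, and hence on the half-plane above it. The gradient estimate for harmonic functions gives (a) for $y\geq2C_1/q$. Claim (c) follows from the oscillation bound and from (b), applied to $t=0$ and $\zeta=iC_1/q$.
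\end{proof}

By (b), the map $\iota$ moves points sideways by a logarithmic amount at most. The next proposition shows that it also moves them upwards by a logarithmic amount.

\begin{prop}\label{prop:lower}
For all $\zeta\in\HH$, we have $qV(\zeta)\geq c\log^+\min(q'y,q'/q)-C$.
\end{prop}

\begin{proof}
We may assume that $y\geq1/q'$. Set $H:=\max(1,q\im\iota(\zeta))$. It suffices to show that
\begin{equation}\label{eqn:logbound}
\log(q'y)\le CH.
\end{equation}
Indeed, this gives the claim for $y\le1/q$, and the minimum principle extends it to $y\geq1/q$.

Let $\tau:=\tau_l$, so that $|\tau|<1/q'$, and set $D:=\Phi^0-\Phi^\tau$. By Lemma~\ref{lem:onescale}(b), we have $|D|\le C/q$ on the half-plane $\Pi:=\{\im w>\kappa/q\}$.

Consider the curve $w(u):=\iota(\re\zeta+iu)$, $u\geq y$. At $\re\zeta+iu$, the values of $\tilde\Phi^0$ and $\tilde\Phi^\tau$ differ by at most $C/q'$, so their hyperbolic distance is at most $C/(q'u)$. By \eqref{eqn:commute} and the Schwarz lemma, the same bound holds for the hyperbolic distance between $\Phi^0(w(u))$ and $\Phi^\tau(w(u))$. The Schwarz lemma also shows that $\im w(u)/u$ is non-increasing. So, whenever $\im w(u)\geq1/q$, Lemma~\ref{lem:onescale}(a) gives
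\[ |D(w(u))|\le C\,\frac{\im w(u)}{q'u}\le\frac Cq\cdot\frac H{q'y}. \]
Let $w_0$ be the last point of the curve at height $H/q$, and let $\sigma$ be the part of the curve from $w_0$ to $\infty$. The estimate above holds on all of $\sigma$.

By Beurling's projection theorem, the harmonic measure of $\sigma$ in $\Pi$ is at least $c$ on the disk $\{|w-w_0|\le H/(4q)\}$. By Lemma~\ref{lem:onescale}(c), there is a point $\omega$ of height $2\kappa/q$ with $|\re\omega-\re w_0|\le C/q$ and $|D(\omega)|\geq c/q$. Comparison with the Green function of $\Pi$ with pole $w_0$ shows that the harmonic measure of $\sigma$ at $\omega$ is at least $c/H$. The two-constants theorem for $qD$ now gives
\[ \frac cH\Bigl(\log\frac{q'y}H-C\Bigr)\le C, \]
and \eqref{eqn:logbound} follows.
\end{proof}

For $t\in\Lambda_{4q_l}$ and $A\geq1$, define
\[ S^l(t,A):=B^l(t,A)\cup\bigl\{\zeta:\im\zeta\geq1/q_l,\ |\re\zeta-x^l(t)|\le A\im\zeta\bigr\}. \]
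We call the second set the \emph{cone} of $S^l(t,A)$. The projection $\chi^l(S^l(t,A))$ is bounded in $\C$, by (H3) and the fact that $\chi^l(\zeta)\to z_0$ as $\im\zeta\to\infty$. By Proposition~\ref{prop:bounds},
\begin{equation}\label{eqn:shallow}
\zeta\in S^l(t,A)\ \text{ and }\ \im\zeta\le A'/q_l\quad\Longrightarrow\quad\zeta\in B^l\bigl(t,C(A,A')\bigr).
\end{equation}

\begin{prop}\label{prop:confine}
For every $A\geq1$ there is $A'\geq A$ such that
\[ \iota_{n,m}\bigl(S^n(t,A)\bigr)\subset S^m(t,A') \]
for all $n\geq m\geq l_0$ and $t\in\Lambda_{4q_m}$.
\end{prop}

\begin{proof}
Let $\zeta_n\in S^n(t,A)$. If $\zeta_n\in B^n(t,A)$, the claim follows from \eqref{eqn:horo}, so suppose that $\zeta_n$ lies in the cone. Set
\[ \zeta_l:=\iota_{n,l}(\zeta_n),\qquad y_l:=\im\zeta_l,\qquad\xi_l:=|\re\zeta_l-x^l(t)|. \]
Note that $y_l\geq y_{l+1}$. Call $l$ \emph{high} if $q_ly_l\geq C_1$.

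We claim that there is $A_1=A_1(A)\geq A$ such that $\xi_l\le A_1y_l$ whenever $l,\dots,n$ are all high. This holds for $l=n$. Suppose that it holds for $l+1,\dots,n$, and let $l\le i<n$. By Proposition~\ref{prop:lower},
\[ \log(q_{i+1}y_{i+1})\le Cq_i(y_i-y_{i+1})+C+\log^+(q_iy_{i+1}). \]
So Proposition~\ref{prop:upper}(b) gives
\[ \xi_i\le\xi_{i+1}+C(y_i-y_{i+1})+\frac C{q_i}\bigl(1+\log A_1+\log^+(q_iy_l)\bigr). \]
We sum over $i$. Since $q_{i+2}\geq2q_i$ and $q_ly_l\geq1$, we have $\sum_{i\geq l}1/q_i\le Cy_l$ and
\[ \sum_{i\geq l}\frac{\log^+(q_iy_l)}{q_i}\le\sum_{i\geq l}\sqrt{\frac{y_l}{q_i}}\le Cy_l. \]
Hence $\xi_l\le(A+C+C\log A_1)y_l$, with $C$ independent of $A_1$. The claim follows if $A_1$ was chosen so that $A+C+C\log A_1\le A_1$.

If $m,\dots,n$ are all high, we are done. Otherwise, let $l\le n$ be the largest index that is not high. If $l=n$, then $\zeta_n\in B^n(t,A')$ by \eqref{eqn:shallow}, for suitable $A'$. If $l<n$, then $\zeta_{l+1}\in S^{l+1}(t,A_1)$, and $q_{l+1}y_{l+1}\le C$ by \eqref{eqn:logbound}. So $\zeta_{l+1}\in B^{l+1}(t,A')$, again by \eqref{eqn:shallow}. In both cases \eqref{eqn:horo} gives $\zeta_m\in B^m(t,A')$.
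\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:continuum}}\label{sec:proof}

We keep the notation of the previous sections. For $u\in P_{4q_m}$, let $\delta_m(u)$ be the distance from $u$ to the nearest other point of $P_{4q_m}$.

\begin{lem}\label{lem:recurrent}
We have $v_{q_m}\to a$. In particular, $\delta_m(a)\to0$ and $\delta_m(v_{q_m})\to0$.
\end{lem}

\begin{proof}
By Proposition~\ref{prop:bounds} and \eqref{eqn:lip}, the horoballs $B^m(0,1)$ and $B^m(\tau_m,1)$ have bounded hyperbolic distance. The second projects to a punctured disk around $v_{q_m}$ whose boundary has length $1$. So this boundary lies in $\chi^m(B^m(0,C))$, and (H3) gives $|v_{q_m}-a|\le C\delta_m(a)\le C|a-z_0|$. Thus the sequence $(v_{q_m})$ is bounded. Exchanging the two cusps, we get
\[ |v_{q_m}-a|\le C\delta_m(v_{q_m})\le C\min_{l<m}|v_{q_m}-v_{q_l}|. \]
For a bounded sequence, the right-hand side tends to $0$.
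\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:continuum}]
Let $n\geq l_0$ and $q:=q_n$, and let $\sigma$ be the vertical line over $x_{5q}(q\theta)$. For $0\le j\le q$, set
\[ \sigma_j:=\Phi^{(q-j)\theta}_{5q,4q}(\sigma). \]
The part of $\sigma$ up to height $1/q$ is mapped into $B^n(j\theta,C)$, by \eqref{eqn:horo}. By Lemma~\ref{lem:onescale}(a), the point of $\sigma$ at height $y\geq1/q$ is mapped to a point of height at least $y$ whose real part is within $C(1+\log(qy))/q\le Cy$ of $x^n(j\theta)$. Thus $\sigma_j\subset S^n(j\theta,A)$, where $A$ is independent of $n$ and $j$.

Let $\gamma_n:=\chi^n(\sigma_0)$. This curve joins $z_0$ to $a$, and $F^j(\gamma_n)=\chi^n(\sigma_j)$. By Proposition~\ref{prop:confine},
\[ \gamma_n\subset\chi^{l_0}\bigl(S^{l_0}(0,A')\bigr)\qquad\text{and}\qquad F^{q_m}(\gamma_n)\subset\chi^m\bigl(S^m(\tau_m,A')\bigr) \]
for $l_0\le m\le n$.

We claim that the sets $\chi^m(S^m(\tau_m,A'))$ are uniformly bounded. For the horoballs, this follows from (H3) and Lemma~\ref{lem:recurrent}. Since $|x^m(\tau_m)|\le C/q_m$, the cone of $S^m(\tau_m,A')$ lies in $S^m(0,A'+C)$. By Proposition~\ref{prop:confine}, its projection lies in $\chi^{l_0}(S^{l_0}(0,A''))$ for a fixed $A''$. This proves the claim.

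So there is a closed disk that contains $\gamma_n$ and $F^{q_m}(\gamma_n)$ for all $l_0\le m\le n$. Let $K$ be a Hausdorff limit of a subsequence of the continua $\overline{\gamma_n}$. Then $K$ is a continuum containing $z_0$ and $a$, and $F^{q_m}(K)$ lies in the same disk for every $m\geq l_0$. The last claim of the theorem is Lemma~\ref{lem:recurrent}.
\end{proof}

\begin{lem}\label{lem:separate}
Let $f=f_a$ be any exponential map, and let $E\subset\C$ be closed and connected.
\begin{enumerate}
\item[(a)] If $E$ is unbounded or contains $a$, then every component of $f^{-1}(E)$ is unbounded.
\item[(b)] If $E$ is unbounded and contains $a$, and $f(z)\notin E$, then the points $z+2\pi ik$, $k\in\Z$, lie in different components of $\C\setminus f^{-1}(E)$.
\end{enumerate}
\end{lem}

\begin{proof}
A compact component of $f^{-1}(E)$ has a bounded open neighbourhood $O$ whose boundary avoids $f^{-1}(E)$. Then $f(O\cap f^{-1}(E))$ is compact and relatively open in $E$, so it equals $E$. Thus $E$ is compact and omits $a$. This proves (a).

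In (b), every component of $\C\setminus E$ is simply connected and omits $a$. So $f$ is injective on each component of $\C\setminus f^{-1}(E)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $p$ be the period of the cycle. There is a continuum $K\subset\C\setminus I(f)$ that contains $a$ and a point $z_0$ of the cycle. In the attracting and parabolic cases, take a curve from $a$ to the cycle through the immediate basin. In the remaining case, use Theorem~\ref{thm:continuum}.

Pull $K$ back along the cycle, applying Lemma~\ref{lem:separate}(a) $p$ times. We obtain an unbounded closed connected set $K'\subset f^{-p}(K)$ that contains $z_0$. Then $E:=K\cup K'$ is closed, connected and unbounded, contains $a$, and is disjoint from $I(f)$. So $I(f)\subset\C\setminus f^{-1}(E)$, and Lemma~\ref{lem:separate}(b) completes the proof.
\end{proof}

\section{Proof of Theorem \ref{thm:siegel}}\label{sec:siegel}

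We recall Yoccoz's description of $\Herm$ \cite{Yo}. The Brjuno sums of $\theta$ are
\[ \Brj_n:=\sum_{l\geq n}\frac{\beta_{l-1}}{\beta_{n-1}}\log\frac1{\alpha_l}. \]
Given $m\geq0$, define a sequence $(R_l)_{l\geq m}$, which we say is \emph{started at $m$}, by $R_m:=0$ and
\[ R_{l+1}:=\begin{cases}e^{R_l}&\text{if }R_l\le\log(1/\alpha_l),\\ \alpha_l^{-1}\bigl(R_l-\log(1/\alpha_l)+1\bigr)&\text{otherwise.}\end{cases} \]
Then $\theta\in\Herm$ if and only if $\Brj_0<\infty$ and, for every $m$, the sequence started at $m$ satisfies $R_n\geq\Brj_n$ for some $n\geq m$.

Set $\Gamma_l(H):=\log^+\min(H,1/\alpha_l)$. From the definition, $R_{l+1}\geq R_l+1$ and
\begin{equation}\label{eqn:R}
R_l\le\alpha_lR_{l+1}+\Gamma_l(R_{l+1})\le R_l+1.
\end{equation}
Heights in our universal covers obey a similar recursion.

\begin{lem}\label{lem:recursion}
Let $\zeta_l=\iota_l(\zeta_{l+1})$, and set $H_i:=\im\zeta_i/\beta_{i-1}$. Then
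\begin{equation}\label{eqn:reclower}
H_l\geq\alpha_lH_{l+1}+c\,\Gamma_l(H_{l+1})-C.
\end{equation}
If $\zeta_{l+1}\in S^{l+1}(0,A)$, then also, with $C$ depending on $A$,
\begin{equation}\label{eqn:recupper}
H_l\le\alpha_lH_{l+1}+C\,\Gamma_l(H_{l+1})+C.
\end{equation}
\end{lem}

\begin{proof}
In the notation of Section~\ref{sec:scales}, with $\zeta=\zeta_{l+1}$, the difference $H_l-\alpha_lH_{l+1}$ lies between $qV(\zeta)$ and $2qV(\zeta)$. Also $\Gamma_l(H_{l+1})$ differs from $\log^+\min(q'y,q'/q)$ by at most $\log2$. So \eqref{eqn:reclower} follows from Proposition~\ref{prop:lower}.

If $\zeta\in B^{l+1}(0,A)$ or $y<C_1/q'$, then $H_l\le C$ by \eqref{eqn:shallow} and \eqref{eqn:horo}. Otherwise \eqref{eqn:recupper} follows from Proposition~\ref{prop:upper}, using (b) if $y\le C_1/q$ and (c) if $y\geq C_1/q$.
\end{proof}

Now suppose that $f$ has a cycle of Siegel disks with rotation number $\theta$, and let $U$ be the disk centred at $z_0$.

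\begin{proof}[Proof of Theorem \ref{thm:siegel}(a)]
Let $Y>0$ and $n\geq l_0$. The point $iY$ belongs to $S^n(0,C)$. By Proposition~\ref{prop:confine}, the points $\zeta_l:=\iota_{n,l}(iY)$ belong to $S^l(0,A)$ for a fixed $A$. So \eqref{eqn:recupper} holds for $l_0\le l<n$, with a constant independent of $Y$ and $n$. Summing gives
\begin{equation}\label{eqn:sum}
Y\le\im\zeta_l\le Y+C\beta_{l-1}(\Brj_l+1).
\end{equation}
In particular, the points $\iota_{n,l_0}(i)$ stay in a compact subset of $\HH$. So a subsequence of the maps $\chi^n=\chi^{l_0}\circ\iota_{n,l_0}$ converges locally uniformly to a holomorphic map $\chi^\infty$. It is non-constant and $1$-periodic, and it tends to $z_0$ as $\im\zeta\to\infty$.

With $q=q_n$, we have $F\circ\chi^n\circ\Phi^\theta_{5q,4q}=\chi^n\circ\Phi^0_{5q,4q}$. By Lemma~\ref{lem:onescale}(a), along a further subsequence and modulo $\Z$, both $\Phi^\theta_{5q,4q}$ and $\Phi^0_{5q,4q}$ converge to real translations. So $F(\chi^\infty(\zeta))=\chi^\infty(\zeta+b)$ for some $b\in\R$. The iterates of $F$ are therefore locally bounded on the domain $\chi^\infty(\HH)$, and hence $\chi^\infty(\HH)\subset U$.

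We show that $\chi^\infty(iY)\to a$ as $Y\to0$. Fix $m\geq l_0$, and let $(R_l)$ be started at $m$. Since $\theta\in\Herm$, there is $r\geq m$ with $R_r\geq\Brj_r$. Let $Y\le\beta_{r-1}$ and $n\geq r$. Then $H_r\le C(R_r+1)$ by \eqref{eqn:sum}.

Let $C_3\geq1$ be at least this constant and the constant in \eqref{eqn:recupper}. Set $E_l:=\max(0,H_l-C_3R_l)$, so that $E_r\le C_3$. For $m\le l<r$ we have $R_{l+1}\geq1$, and so
\[ \Gamma_l(H_{l+1})\le\Gamma_l(R_{l+1})+\log(C_3+E_{l+1}). \]
By \eqref{eqn:recupper} and \eqref{eqn:R},
\[ E_l\le\alpha_lE_{l+1}+C_3\log(C_3+E_{l+1})+2C_3\le\bigl(\alpha_l+\tfrac1{10}\bigr)E_{l+1}+C. \]
Since $(\alpha_l+\frac1{10})(\alpha_{l+1}+\frac1{10})<\frac34$, it follows that $H_m=E_m\le C$, with $C$ independent of $m$, $r$, $n$ and $Y$.

By \eqref{eqn:shallow} and (H3), we get $|\chi^n(iY)-a|\le C\delta_m(a)$. Letting $n\to\infty$ along the subsequence, we see that
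\[ |\chi^\infty(iY)-a|\le C\delta_m(a)\qquad(0<Y\le\beta_{r-1}). \]
As $\delta_m(a)\to0$, the curve $Y\mapsto\chi^\infty(iY)$ lands at $a$. Since $a$ is omitted, its successive preimages along the cycle of Siegel disks tend to $\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:siegel}(b)]
Since $a\in J(f)$, we have $U\setminus\{z_0\}\subset X_N$ for all $N$. The linearizing coordinate gives a universal covering $\varphi:\HH\to U\setminus\{z_0\}$ of period $1$. It lifts to maps $\varphi_l:\HH\to\HH$ as in (H4), with $\chi^l\circ\varphi_l=\varphi$ and $\varphi_l=\iota_l\circ\varphi_{l+1}$.

Fix $\xi\in\HH$, and set $\zeta_l:=\varphi_l(\xi)$ and $Y:=\im\xi$. Then $H_l\geq Y/\beta_{l-1}$ for all $l\geq l_0$. So $\Gamma_l(H_{l+1})=\log(1/\alpha_l)$ for large $l$. Multiplying \eqref{eqn:reclower} by $\beta_{l-1}$ and summing, we see that $\Brj_0<\infty$. Hence $\beta_{n-1}\Brj_n\to0$, and $H_n\geq\Brj_n$ for all large $n$.

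Since $\theta\notin\Herm$, there is $m_0$ such that the sequence started at $m_0$ satisfies $R_n<\Brj_n$ for all $n\geq m_0$. Thus $H_n\geq R_n$ for all large $n$.

Let $c_2\le1$ and $C\geq1$ be constants for which \eqref{eqn:reclower} holds, and set $C_4:=C+c_2\log(2/c_2)$. Let $m\geq\max(l_0,m_0)$ be so large that $c_2R_m\geq8C_4$; this condition does not involve $\xi$. Take $n>m$ with $H_n\geq R_n$. Define $E_n:=0$ and $E_l:=\alpha_lE_{l+1}+C_4$, so that $E_l\le4C_4$. We claim that
\[ H_l\geq c_2R_l-E_l\qquad(m\le l\le n). \]
If this holds for $l+1$, then $H_{l+1}\geq c_2R_{l+1}/2$, and so $\Gamma_l(H_{l+1})\geq\Gamma_l(R_{l+1})-\log(2/c_2)$. Now \eqref{eqn:reclower} and \eqref{eqn:R} give the claim for $l$.

Hence, for every large $m$, we have $\im\varphi_m\geq c_2R_m\beta_{m-1}/2$ on all of $\HH$. As $R_m\to\infty$, Proposition~\ref{prop:bounds} shows that, for large $m$, the disk $U$ is relatively compact in a topological disk
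\[ \Omega_m:=\{z_0\}\cup\chi^m\bigl(\{\im\zeta>C/q_m\}\bigr). \]
This disk contains none of the points $f^i(a)$ with $i\le q_m$.

Every Fatou component $W$ is mapped into $U$ by some iterate $f^i$. Choose $m$ large with $q_m\geq i$. Then $W$ is the image of $U$ under a univalent branch of $f^{-i}$ defined on $\Omega_m$. So $W$ is bounded. Finally, $a\notin\overline W$ because $f^i(a)\notin\overline U$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:julia}]
In each of the three listed cases, there is a curve $E$ from $a$ to $\infty$ that lies in the Fatou set, except possibly for $a$. In the Siegel case this is Theorem~\ref{thm:siegel}(a). In the other two cases, the Fatou component of $a$ contains such a curve, obtained by pulling back a curve in a left half-plane along the cycle. Since $a$ is omitted, $f^{-1}(E)$ lies in the Fatou set. By Lemma~\ref{lem:separate}(b), $J(f)$ is disconnected.

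In all other cases, either $J(f)=\C$, or every Fatou component is bounded and simply connected by Theorem~\ref{thm:siegel}(b). If $J(f)$ were disconnected, then by \cite[Lemma 3.1]{R11} it would be separated by a closed connected set disjoint from it. This set would lie in a single Fatou component $W$. But $\C\setminus W$ is connected and contains $J(f)$, a contradiction.
\end{proof}

\end{document}
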